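\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CN}{\mathrm{CN}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\otimes}
\newcommand{\ra}{\rightarrow}
\newcommand{\tw}{\widetilde{\omega}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\nid}{\noindent}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
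\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{Rigidity of conformal nets and invertible phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finite conformal nets fall into countably many Morita equivalence classes, so that there are only countably many 3-dimensional local topological field theories with values in conformal nets. Neither chirality nor positivity of energy is assumed. The proof rests on a rigidity theorem valid in every dimension: the Brauer group of invertible quasi-local algebras on $\ZZ^d$, with infinite-dimensional local algebras, is countable, and the Brauer class is locally constant in translation-invariant families. In particular, bosonic invertible phases in the sense of Jones, Sopenko, and Thorngren form a countable group in each dimension. These results follow from a gap theorem: a tensor factor of a spin system is trivial as soon as it is sufficiently weakly entangled with its complement in some product state.
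\end{abstract}

\maketitle

A topological field theory is supposed to record the part of a quantum system that cannot be deformed. For Reshetikhin--Turaev theories this expectation is a theorem, known as Ocneanu rigidity: modular categories have no deformations, and there are only countably many of them~\cite{eno}. Bartels, Douglas, and Henriques extended 3-dimensional field theory down to points by assigning to the point a conformal net~\cite{bdh}. A conformal net is an analytic object, and it is not specified by finitely many numbers subject to polynomial equations. Indeed, the nets in question are meant to include the spatial slices of full conformal field theories, and those come in continuous families. One can therefore ask whether the passage to points introduces moduli that the modular category does not see. The same question arises, in every dimension, for invertible phases of lattice systems with infinite-dimensional sites~\cite{jst}. In this paper we show that in both settings there are only countably many equivalence classes.

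\section*{Overview and statement of results}

\subsection*{Countability of local field theories}
Conformal nets are coordinate-free nets in the sense of~\cite{bdh,bdh1}. A net is \emph{finite} if it is a finite direct sum of irreducible nets of finite $\mu$-index. Finite nets, defects, sectors, and intertwiners form a symmetric monoidal tricategory $\CN$~\cite{bdh3,bdh4}, whose objects are fully dualizable~\cite{bdh5}. Two nets are \emph{Morita equivalent} if they are equivalent objects of $\CN$, that is, if there is an invertible defect between them.

\begin{theorem}\label{thm-nets}
There are only countably many Morita equivalence classes of finite conformal nets.
\end{theorem}

\nid The cobordism hypothesis~\cite{lurie} identifies framed local field theories, up to equivalence, with equivalence classes of fully dualizable objects. Granting, as in~\cite{bdh}, that it applies to this model of tricategories, we obtain:

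\begin{corollary}
Up to equivalence, there are only countably many 3-dimensional framed local field theories with values in $\CN$.
\end{corollary}

\subsection*{Rigidity of invertible phases}
Two nets with the same representation category will be compared by an element of a group $\Br(\ZZ)$ introduced by Jones, Sopenko, and Thorngren~\cite{jst}. An element of $\Br(\ZZ^d)$ is represented by a \emph{splitting} $T = X \ot Y$ of a spin system $T$ on $\ZZ^d$, that is, a tensor decomposition that respects locality up to a finite range $r$. The class $[X]$ is the obstruction to $X$ being, stably, a spin system itself. Precise definitions are in Section~1.

\begin{theorem}\label{thm-br}
For every $d \geq 1$ the group $\Br(\ZZ^d)$ is countable. On the space of translation-invariant splittings of a given range, with the topology of convergence of matrix elements, the class $[X]$ is locally constant.
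\end{theorem}

\nid By~\cite[Theorem A]{jst}, the group $\Br(\ZZ^d)$ is isomorphic to the group of bosonic invertible phases on $\ZZ^{d+1}$, and to the group of stable classes of quantum cellular automata on $\ZZ^{d+1}$, both as defined there with infinite-dimensional sites.

\begin{corollary}
These groups of invertible phases and of quantum cellular automata are countable.
\end{corollary}

The analytic content of both theorems is the following gap.

\begin{theorem}\label{thm-gap}
For every $d\geq 1$ there is an $\varepsilon_d > 0$ with the following property. Let $T = X \ot Y$ be a splitting of range $r$ on $\ZZ^d$, and let $\omega$ be a pure product state of $T$. If the mutual information of $X(B)$ and $Y(B)$ in the state $\omega$ is at most $\varepsilon_d$ for every cube $B$ of side $3r$, then $[X] = 0$.
\end{theorem}

\nid The constant depends neither on the range nor on the dimensions of the sites.

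\subsection*{Background and synopsis}
The $E_8$ net defines a nonzero element of $\Br(\ZZ)$, and it is conjectured in~\cite{jst} that $\Br(\ZZ)$ is infinite cyclic on this element. We do not prove that conjecture. Theorem~\ref{thm-br} is, to our knowledge, the first upper bound on the size of any of the groups $\Br(\ZZ^d)$.

With finite-dimensional sites much more is known. Splittings are then the invertible subalgebras of Haah~\cite{haah}. They are trivial on the line~\cite{fh}, and the translation-invariant ones of a given size are described by finitely many polynomial equations. None of this survives when the sites are infinite-dimensional. There are rounding theorems with dimension-independent constants, due to Kitaev~\cite{kitaev} and to Ranard, Walter, and Witteveen~\cite{rww}, but they assume closeness in operator norm. That topology is not separable, and so it cannot be used for counting. The hypothesis of Theorem~\ref{thm-gap} concerns only a single state.

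On the side of field theory, Freed, Scheimbauer, and Teleman have localized all Reshetikhin--Turaev theories in an algebraically defined target~\cite{fst}; our concern is the size of the analytic target $\CN$. The principle that anyons determine a phase up to an invertible one is familiar, and a version for lattice states appears in~\cite{anyons}. We prove the version for coordinate-free nets that we need. It adapts the folding construction of~\cite{jst} and the use of split half-line representations by Jones~\cite{jones}.

The first section treats spin systems. We show that the Brauer class is unchanged by coarse-graining and that every class has a translation-invariant representative. These two arguments are modeled on the finite-dimensional ones in~\cite{fhh,haah}. We then construct a shallow circuit that squares the amplitude of the entanglement between $X$ and $Y$. Iterating it is a Newton scheme, in the spirit of~\cite{bhm}. The iterates are stacked in an infinite tensor product, and an Eilenberg swindle across length scales proves Theorem~\ref{thm-gap}. Theorem~\ref{thm-br} follows. The second section attaches a Brauer class to a pair of nets, builds an invertible defect when the class vanishes, and proves Theorem~\ref{thm-nets}. It ends with two examples.

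\section{Splittings of spin systems}

\subsection*{Quasi-local algebras}
Hilbert spaces and preduals are separable, inner products are linear in the second variable, and tensor products of von Neumann algebras are spatial. We give $\ZZ^d$ the supremum metric and write $S^{+r}$ for the closed $r$-neighborhood of $S$.

A \emph{quasi-local algebra} $X$ assigns a von Neumann algebra $X(S)$ to each finite $S \subset \ZZ^d$, with $X(\emptyset)=\CC$ and with normal unital inclusions $X(S) \subset X(S')$ for $S \subset S'$, such that the algebras of disjoint sets commute. We also write $X$ for the union of these algebras. An isomorphism has \emph{spread} $r$ if it and its inverse map the algebra of $S$ normally into the algebra of $S^{+r}$. The symbol $\cong$ denotes an isomorphism of finite spread.

A \emph{spin system} is a quasi-local algebra of the form $T(S) = B(K_S)$, where $K_S = \bigotimes_{x \in S} K_x$ and the $K_x$ are nonzero Hilbert spaces. The spin system with all $K_x = \ell^2$ is called $\Mat$. We say $X$ is \emph{invertible} if $X \ot Y$ is isomorphic, with finite spread, to a spin system for some $Y$. Following~\cite{jst}, $\Br(\ZZ^d)$ is the group of invertible algebras under $\ot$, where $[X] = [X']$ if $X \ot \Mat \cong X' \ot \Mat$.

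\begin{definition}
A \emph{splitting} of range $r \geq 1$ of a spin system $T$ is a pair of quasi-local algebras $(X,Y)$, with an identification $T = X \ot Y$ that gives normal inclusions
\[
X(S) \ot Y(S) \subset T(S) \subset X(S^{+r}) \ot Y(S^{+r}).
\]
\end{definition}

\nid Suppose $X \ot Y \cong T$ with spread $r$. Slicing by a state of $Y$ shows that $X \cap T(S) = X(S^{+r}) \cap T(S)$. Hence the algebras $X \cap T(S)$ and $Y \cap T(S)$ form a splitting whose members are isomorphic to $X$ and $Y$, and every Brauer class comes from a splitting. In the same way, an automorphism $\alpha$ of $T$ of spread $s$ takes a splitting of range $r$ to a splitting $(\alpha X, \alpha Y)$ of range $r + 2s$ and of the same class, with local algebras $\alpha(X) \cap T(S)$ and $\alpha(Y)\cap T(S)$.

Parts of sites that belong to one member of a splitting can be discarded.

\begin{lemma}\label{lem-trim}
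Let $(X,Y)$ be a splitting, and suppose $K_x = K_x^X \ot K_x^0 \ot K_x^Y$ with $B(K_x^X) \subset X$ and $B(K_x^Y) \subset Y$. Let $T^0$ be the spin system with sites $K^0_x$. Then $X^0(S) = X \cap T^0(S)$ and $Y^0(S) = Y \cap T^0(S)$ form a splitting of $T^0$, and $[X^0] = [X]$.
\end{lemma}

\begin{proof}
We may assume $X(S) = X \cap T(S)$. This algebra contains $B(K_S^X)$ and commutes with $B(K_S^Y)$, so it equals $B(K_S^X) \ot X^0(S)$. The same holds for $Y$. Slicing by a state on the discarded factors turns $T^0(S) \subset X(S^{+r}) \ot Y(S^{+r})$ into $T^0(S) \subset X^0(S^{+r}) \ot Y^0(S^{+r})$.
\end{proof}

\subsection*{Half-spaces, blocking, and translations}

\begin{lemma}\label{lem-half}
Let $T = X\ot Y$ and $T' = X'\ot Y'$ be splittings. Suppose that $X(S) = X'(S)$, compatibly with inclusions, for all $S$ in a coordinate half-space $H$. Then $[X] = [X']$.
\end{lemma}

\begin{proof}
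Let $r$ be a common range. The algebras $W = X' \ot Y$ and $V = Y' \ot X$ split $T' \ot T$, and $[W] = [X'] - [X]$. If $x^{+r} \subset H$, the inclusion $T(x) \subset X(x^{+r}) \ot Y(x^{+r}) = W(x^{+r})$ defines a type I factor $E_x \subset W$. These factors commute, and $W(S) \subset \bigvee_{x \in S} E_x$ whenever $S^{+r} \subset H$.

At each such $x$, adjoin to the spin system a new copy $A_x$ of $T(x)$, and assign it to the second member of the splitting. The swap unitaries in $E_x \ot A_x$ commute with one another and have bounded supports. Conjugation by all of them is therefore an automorphism of finite spread. After applying it, the first member contains every $A_x$. The second member contains $V$ and every $E_x$, and hence contains $(T' \ot T)(x)$ whenever $x^{+2r} \subset H$. By Lemma~\ref{lem-trim}, $[W] = [W^0]$ for a splitting $(W^0,V^0)$ of a spin system whose sites deep inside $H$ are one-dimensional.

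Let $\tau$ be the unit translation pointing out of $H$, and put $Z = \bigotimes_{n \geq 0} \tau^n W^0$. On each finite set this is a finite tensor product. It is invertible, with inverse $\bigotimes_{n \geq 0} \tau^n V^0$. Since $Z = W^0 \ot \tau Z \cong W^0 \ot Z$, we have $[W^0] = 0$.
\end{proof}

For a Lipschitz map $f$ with finite fibers, put $f_*X(S) = X(f^{-1}S)$. This operation preserves tensor products, isomorphisms of finite spread, spin systems, and splittings. \emph{Blocking by $L$} is pushforward along the map that replaces each coordinate $t$ by $\lfloor t/L \rfloor$. It turns a splitting of range $L$ into one of range $1$.

\begin{corollary}\label{cor-block}
Blocking does not change the Brauer class.
\end{corollary}

\begin{proof}
Block one coordinate at a time, first for $t \geq 0$ and then for $t < 0$. Each step leaves a half-space untouched.
\end{proof}

\begin{lemma}\label{lem-periodic}
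Every class in $\Br(\ZZ^d)$ is represented by a translation-invariant splitting of $\Mat$.
\end{lemma}

\begin{proof}
Let $T = X \ot Y$ have range $r$. Let $\mathbf T$ be the spin system on $\ZZ^d \times \ZZ$ with a copy $X_n \ot Y_n$ of $T$ in each layer $n$. Let $\beta$ be the automorphism that moves $X_n$ to $X_{n-1}$ and fixes $Y_n$. It has spread $r$.

For $P \subset \ZZ^{d+1}$, let $\partial P$ be the set of points within distance $r$ of both $P$ and $P^c$. In the splitting $(\beta \mathbf T(P), \beta \mathbf T(P^c))$, every site outside $\partial P$ belongs to one of the members. Lemma~\ref{lem-trim} gives a splitting over $\partial P$, with first member $A_P(S) = \beta \mathbf T(P) \cap \mathbf T(S)$ for $S \subset \partial P$. This algebra depends only on $P \cap S^{+r}$.

Take $P_1 = \{n \geq 0\}$, $P_2 = \{x_1 \geq 0\}$, and $P = P_1 \cap P_2$. The map $g(x,n) = (x_1 - n, x_2, \dots, x_d)$ has finite fibers on all three boundaries. The algebra $g_*A_P$ agrees with $g_*A_{P_1}$ where the first coordinate is large, and with $g_*A_{P_2}$ where it is very negative. By Lemma~\ref{lem-half}, all three have the same class. That class is $[X]$, because $A_{P_1}$ is the tensor product of $X_{-1}$ with $r$ full layers.

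The splitting containing $g_*A_{P_2}$ is invariant under translation of the first coordinate, since $\beta$ and $P_2$ are invariant under translation of $n$. It retains any translation invariance that $(X,Y)$ had in the other coordinates. Repeat this for each coordinate, and then tensor the second member with $\Mat$.
\end{proof}

\subsection*{Purification}
Fix a splitting $T = X \ot Y$ and unit vectors $\Omega_x \in K_x$. Let $\omega$ be the resulting product state, and put $\Omega_S = \bigotimes_{x\in S}\Omega_x$ and $q_x = 1 - \kb{\Omega_x}{\Omega_x}$. The product of the marginals, $\tw = \omega|_X \ot \omega|_Y$, is another locally normal state of $T$.

\begin{definition}
The \emph{impurity} of $(X,Y,\omega)$ is $\eta = \sup_x \tw(q_x)^{1/2}$.
\end{definition}

\nid Thus $\eta = 0$ exactly when $X$ and $Y$ are uncorrelated. Blocking by $L$ multiplies $\eta$ by at most $L^{d/2}$. In this subsection the constants implicit in $O(\cdot)$ depend only on $d$.

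\begin{proposition}\label{prop-newton}
There is an integer $s = s(d)$ with the following property. If $(X,Y,\omega)$ has range $1$ and impurity $\eta$, then there is an automorphism $\alpha$ of $T$, of spread $s$, such that $(\alpha X, \alpha Y, \omega)$ has impurity $O(\eta^2)$. It is given by a circuit of depth $O(1)$ whose gates have diameter at most $2$ and lie within $\eta$ of the identity.
\end{proposition}

\nid The idea is to replace $\omega$ by the leading eigenvector of $\tw$. In a finite system that vector is exactly unentangled, and to first order in $\eta$ it differs from $\Omega$ by a sum of local terms.

\begin{proof}
We may assume that $\eta$ is smaller than any fixed constant, since otherwise $\alpha = \mathrm{id}$ will do.

(1) \emph{The circuit.} For a nonempty finite set $S$, define $\chi_S \in \bigotimes_{x \in S} \Omega_x^\perp$ by
\[
\langle \kappa, \chi_S \rangle = \tw\big(\kb{\Omega_S}{\kappa}\big), \qquad \kappa \in \textstyle\bigotimes_{x \in S} \Omega_x^\perp.
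\]
For a unit vector $\kappa$ and $x \in S$ we have $\kb{\kappa}{\kappa} \leq q_x$, so $\|\chi_S\| \leq \eta$ by Cauchy--Schwarz. Put $h_S = \kb{\chi_S}{\Omega_S} - \kb{\Omega_S}{\chi_S}$. The gates are the unitaries $\exp(h_S)$ with $\operatorname{diam} S \leq 2$. Each support meets boundedly many others, so the gates can be arranged in $D = D(d)$ layers with disjoint supports in each layer. Let $\alpha(a) = U^*aU$, where $U$ is the formal product of the layers, and let $s = 2D$.

(2) \emph{A finite model.} Fix a site $x_0$, write $B_k$ for the ball of radius $k$ about it, and put $R = 3s + 4$. Represent $X(B_{R+1})$ and $Y(B_{R+1})$ faithfully and normally on Hilbert spaces $H_X$ and $H_Y$, with unit vectors $\zeta_X$ and $\zeta_Y$ that induce $\omega$. Then $T(B_R)$ acts on $H = H_X \ot H_Y$, and $\zeta = \zeta_X \ot \zeta_Y$ induces $\tw$ on it. Let $\Theta$ be the normalization of $\prod_{x \in B_R}(1 - q_x)\,\zeta$. This vector induces $\omega$ on $T(B_R)$, and $\langle \zeta, \Theta \rangle = 1 - O(\eta^2)$.

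In the Schmidt decomposition $\Theta = \sum_i c_i\, e_i \ot f_i$, the largest coefficient is therefore $c_1 = 1 - O(\eta^2)$. Let $\rho$ be the tensor product of the two reduced density operators of $\Theta$, and let $\vartheta = \Tr(\rho\,\cdot\,)$. Put $\xi = e_1 \ot f_1$. Since $\rho\Theta = \sum_i c_i^5\, e_i \ot f_i$, we have
\begin{equation}\label{eq-xi}
\rho\Theta = \xi + O(\eta^2), \qquad \vartheta\big(\kb{\Theta}{\Theta}\big) = 1 - O(\eta^2).
\end{equation}
Moreover $\vartheta = \tw$ on $T(B_{R-1})$, because this algebra lies in $X(B_R) \ot Y(B_R)$.

Write $H = K_{B_{R-1}} \ot K_*$ and $\Theta = \Omega_{B_{R-1}} \ot \Omega_*$. We treat $*$ as one more site, with $q_* = 1 - \kb{\Omega_*}{\Omega_*}$. By~\eqref{eq-xi}, $\vartheta(q_*) = O(\eta^2)$.

(3) \emph{Distant excitations are independent.} Let $x \in B_{R-1}$, and let $b \in B(H)$ commute with $X(x^{+2})$ and $Y(x^{+2})$. We claim that
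\begin{equation}\label{eq-ind}
\vartheta(q_x b) = \vartheta(q_x)\,\vartheta(b).
\end{equation}
We have $q_x \in X(x^{+1}) \ot Y(x^{+1})$ and $b \in X(x^{+2})' \ot Y(x^{+2})'$, with commutants taken on $H_X$ and $H_Y$. By normality and symmetry, it is enough to show that $a \in X(x^{+1})$ and $a' \in X(x^{+2})'$ are uncorrelated in $\Theta$. The operator $a' \ot 1$ commutes with $X(x^{+2}) \ot Y(x^{+2})$, and hence with $T(x^{+1})$. This type I factor contains $a \ot 1$, and $\Theta$ is pure on it. The claim follows. It applies to $b = q_y$ for $y\in B_{R-1}$ with $|x - y| > 2$, and to $b = q_*$ if $x \in B_{R-3}$.

(4) \emph{The first-order expansion.} Decompose $H$ according to the set $S \subset B_{R-1} \cup \{*\}$ of sites at which $q_x = 1$. The $\emptyset$-component of $\rho\Theta$ is $\Theta + O(\eta^2)$. For $S \neq \emptyset$, the $S$-component has norm at most $\vartheta(\prod_{x \in S} q_x)^{1/2} = O(\eta)$. By~\eqref{eq-ind}, this norm is $O(\eta^2)$ if $S$ contains two sites at distance more than $2$, or contains both $*$ and a site of $B_{R-3}$.

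Now let $\emptyset \neq S \subset B_{R-1}$, and let $p$ be the product of the $1 - q_y$ over all other sites, including $*$. For a unit vector $\kappa$ as in (1), the coefficient of $\kappa \ot \bigotimes_{y \notin S}\Omega_y$ in $\rho\Theta$ is $\vartheta(p\,\kb{\Omega_S}{\kappa})$. By Cauchy--Schwarz, it differs from $\vartheta(\kb{\Omega_S}{\kappa}) = \langle \kappa, \chi_S \rangle$ by at most $\vartheta(1-p)^{1/2}\eta = O(\eta^2)$. So the $S$-component is $h_S\Theta + O(\eta^2)$. Adding up the boundedly many components, we get
\[
\xi = \Theta + \sum_{S \subset B_{R-1},\ \operatorname{diam} S \leq 2} h_S \Theta + \nu + O(\eta^2),
\]
where $\|\nu\| = O(\eta)$ and $q_y\nu = 0$ for all $y \in B_{R-3}$.

From now on let $U$ be the product of only those gates that are supported in $B_{R-1}$. It implements $\alpha$ and $\alpha^{-1}$ on $T(B_{R-1-s})$. Since $U^* = 1 - \sum h_S + O(\eta^2)$, we have $U^*\xi = \Theta + \nu + O(\eta^2)$. Therefore
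\begin{equation}\label{eq-small}
\|q_y U^*\xi\| = O(\eta^2) \qquad\text{for } y \in B_{R-3}.
\end{equation}

(5) \emph{The new impurity.} Let $\xi'$ be the normalization of $U \prod_{y \in B_{2s+1}}(1 - q_y)\, U^*\xi$. By~\eqref{eq-small}, $\|\xi' - \xi\| = O(\eta^2)$. By construction, $\xi'$ induces $\omega \circ \alpha$ on $T(B_{s+1})$.

The projection $q' = \alpha^{-1}(q_{x_0})$ lies in $X(B_{s+1}) \ot Y(B_{s+1})$. Let it act on $H \ot H$ through the factor $H_X$ of the first copy and the factor $H_Y$ of the second. The impurity of $(\alpha X, \alpha Y, \omega)$ at $x_0$ is then $\|q'(\xi' \ot \xi')\|$. Up to $O(\eta^2)$, this equals $\|q'(\xi \ot \xi)\|$. Because $\xi$ is a product vector, the latter equals $\|q'\xi\| = \|q_{x_0}U^*\xi\|$, which is $O(\eta^2)$ by~\eqref{eq-small}.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm-gap}}
We recall infinite tensor products; see~\cite{bures}. Given von Neumann algebras $A_k$ with normal states $\varphi_k$, choose faithful normal representations $H_k$ with unit vectors $\xi_k$ inducing $\varphi_k$. Let $\bigotimes_k (A_k,\varphi_k)$ be the von Neumann algebra generated by the $A_k$ on $\bigotimes_k (H_k,\xi_k)$. It is canonically independent of the choices. Indeed, passing to a direct sum of two choices does not change the algebra, and in the direct sum the two vectors are related by a unitary of the commutant. The algebra is also unchanged if the $\varphi_k$ are replaced by the states of unit vectors $\xi_k'$ with $\sum_k \|\xi_k - \xi'_k\| < \infty$, since the Hilbert space is then unchanged. We call such sequences of states \emph{equivalent}.

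\begin{proposition}\label{prop-gap}
There is an $\eta_d > 0$ such that $[X] = 0$ whenever $(X,Y,\omega)$ has range $1$ and impurity at most $\eta_d$.
\end{proposition}

\begin{proof}
Put $(X_0,Y_0,\omega_0) = (X,Y,\omega)$. Given $(X_k,Y_k,\omega_k)$, a splitting of range $1$ of a spin system $T_k$ with a product state, let $\alpha_k$ be the circuit of Proposition~\ref{prop-newton}. Define $(X_{k+1},Y_{k+1},\omega_{k+1})$ by blocking $(\alpha_kX_k,\alpha_kY_k,\omega_k)$ by $L = 2s+1$. It again has range $1$. The impurities satisfy $\eta^{(k+1)} \leq C(\eta^{(k)})^2$ with $C=C(d)$. Taking $\eta_d = 1/(2C)$ makes them summable.

Stack all of these systems on the same lattice:
\[
Z(S) = \bigotimes_{k \geq 0} \big(X_k(S),\omega_k\big), \qquad Z'(S) = \bigotimes_{k \geq 0} \big(Y_k(S),\omega_k\big).
\]
The algebras $T_\infty(S) = \bigotimes_k (T_k(S),\omega_k)$ form a spin system, because the $\omega_k$ are pure product states.

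We first show that $Z$ is invertible. Fix $S$. A vector inducing $\tw_k$ on $T_k(S)$ is moved by at most $|S|^{1/2}\eta^{(k)}$ by the projection $\prod_{x \in S}(1-q_x)$, and the normalized image induces $\omega_k$. So the sequences $(\omega_k)$ and $(\tw_k)$ are equivalent on the algebras $T_k(S)$. It follows that
\[
Z(S) \ot Z'(S) = \bigotimes_k \big(X_k(S) \ot Y_k(S),\tw_k\big) = \bigotimes_k \big(X_k(S) \ot Y_k(S),\omega_k\big).
\]
Hence $Z(S) \ot Z'(S) \subset T_\infty(S) \subset Z(S^{+1}) \ot Z'(S^{+1})$, and $(Z,Z')$ is a splitting.

Next, for fixed $S$, the restrictions of $\alpha_k^{\pm1}$ to $T_k(S)$ are implemented by a bounded number of gates, each within $\eta^{(k)}$ of the identity. So $(\omega_k \circ \alpha_k^{\pm1})$ is also equivalent to $(\omega_k)$. Thus $\bigotimes_k \alpha_k$ and its inverse extend normally to the local algebras of $T_\infty$, giving an automorphism of spread $s$. It restricts to an isomorphism $Z \cong \bigotimes_{k \geq 0} (\alpha_kX_k,\omega_k)$.

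Blocking the right-hand side by $L$ gives $Z_1 = \bigotimes_{k \geq 1}(X_k,\omega_k)$. By Corollary~\ref{cor-block}, $[Z_1] = [Z]$. But $Z = X \ot Z_1$, so $[X] = 0$.
\end{proof}

To deduce Theorem~\ref{thm-gap}, block by $r$. Let $p$ be the projection onto the product vector of one block, and let $B$ be the concentric cube of side $3r$. Then $p \in X(B) \ot Y(B)$ and $\omega(p) = 1$. The mutual information is the relative entropy of $\omega$ with respect to $\tw$ on this algebra. By monotonicity of relative entropy, it is at least $-\log \tw(p) \geq \tw(1-p)$. So $\varepsilon_d = \eta_d^2$ has the required property. \qed

\subsection*{Proof of Theorem~\ref{thm-br}}
Let $T = \Mat$, and let $\mathcal S_r$ be the set of its translation-invariant splittings of range $r$. The \emph{flip} of $(X,Y) \in \mathcal S_r$ is the involution $F$ of $T \ot T$ that exchanges the two copies of $X$ and fixes both copies of $Y$. It has spread $r$. The topology in the theorem is the coarsest one for which the matrix elements $\langle \xi, F(a)\zeta \rangle$ are continuous, where $a \in B(K_S \ot K_S)$ has finite rank and $\xi,\zeta \in K_{S^{+r}} \ot K_{S^{+r}}$. Countably many of these functions suffice, so $\mathcal S_r$ is second countable.

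Fix $(X,Y) \in \mathcal S_r$ with flip $F$, and a translation-invariant pure product state $\omega$ of $T \ot T$. Let $(X',Y') \in \mathcal S_r$ have flip $F'$. The algebras $W = X \ot Y'$ and $V = Y \ot X'$ split $T \ot T$. So $(FW,FV)$ is a splitting of range $3r$ and of class $[X] - [X']$. Block it by $3r$, and let $\eta$ be its impurity in the state $\omega$. If $(X',Y') = (X,Y)$, then $FW = 1 \ot T$ and $FV = T \ot 1$, so $\eta = 0$.

We show that $\eta$ is continuous at this point. By translation invariance, $\eta^2 = \tw(q)$ for the projection $q$ of a single block. Label the factors of $T^{\ot 4}$ by $1,\dots,4$, and let $\sigma_{24}$ exchange factors $2$ and $4$. The automorphism $F_{13}\,\sigma_{24}\,F'_{24}$ exchanges the two copies of $W$ and fixes those of $V$. Therefore
\[
\eta^2 = \lambda\big(F'_{24}(b)\big), \qquad \lambda = (\omega F \ot \omega F) \circ F_{13}\,\sigma_{24}, \qquad b = F(q) \ot 1.
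\]
Neither the state $\lambda$ nor the projection $b$ depends on $(X',Y')$.

Let $b$ be supported in $S$. Given $\delta > 0$, choose a finite-rank projection $e \in B(K_S \ot K_S)$, acting in factors $2$ and $4$, with $\lambda(F_{24}(e)) > 1 - \delta$. The same inequality holds for $F'$ near $F$. For such $F'$, replacing $b$ by $ebe$ changes $\lambda(F'_{24}(b))$ by at most $2\sqrt\delta$. The operator $ebe$ is a finite sum of finite-rank operators in factors $2,4$ tensored with operators in factors $1,3$. So $\lambda(F'_{24}(ebe))$ is continuous in $F'$, which proves the assertion.

By Proposition~\ref{prop-gap} and Corollary~\ref{cor-block}, $[X'] = [X]$ on a neighborhood of $(X,Y)$. A locally constant function on a second countable space takes countably many values. By Lemma~\ref{lem-periodic}, every class occurs on some $\mathcal S_r$. Hence $\Br(\ZZ^d)$ is countable. \qed

\section{Finite nets and Morita equivalence}

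\subsection*{Complete extensions}
Let $\cA$ be an irreducible conformal net of finite $\mu$-index whose algebras are of type III. We restrict it to compact intervals of $\RR$. Its sectors of finite dimension, realized as localized endomorphisms, form a unitary braided fusion category $\Rep(\cA)$, and $\mu(\cA) = \sum_a d_a^2$, summed over the simple objects. For coordinate-free nets see~\cite[Section 3]{bdh1}; the formula results from taking dimensions in the decomposition of the annulus sector given there.

A connected commutative Q-system in $\Rep(\cA)$ defines a local net of factors $\cQ \supset \cA$ on $\RR$~\cite{lr,bklr}. The construction is algebraic and does not use positivity of energy. It has the following properties.
\begin{enumerate}
\item[(E1)] The subfactors $\cA(I) \subset \cQ(I)$ are irreducible, of a fixed finite index $\lambda$.
\item[(E2)] For each interval $J$ there are an isometry $v_J \in \cQ(J)$ and a locally normal homomorphism $\gamma_J : \cQ \ra \cA$, conjugate to the inclusion, such that $v_Jc = \gamma_J(c)v_J$ for $c \in \cQ$. For $I \supset J$ we have $\gamma_J(\cQ(I)) \subset \cA(I)$ and $\cQ(I) = \cA(I)v_J$. In particular $\cQ$ is additive, also for abutting intervals.
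\item[(E3)] The endomorphism $\theta_J = \gamma_J|_\cA$ is localized in $J$, and its unitary equivalence class is independent of $J$. For $I \supset J$, the $\cA(I)$-bimodule $L^2\cQ(I)$ is $L^2\cA(I)$ with one action twisted by $\theta_J$.
\end{enumerate}

\begin{definition}
The extension $\cA \subset \cQ$ is \emph{complete} if $\lambda^2 = \mu(\cA)$.
\end{definition}

\nid Tensor products of complete extensions are complete. The main example comes from two such nets $\cN$ and $\cM$ with a unitary braided equivalence $\Rep(\cN) \simeq \Rep(\cM)$. The Longo--Rehren Q-system $\bigoplus_a a \ot \bar a$~\cite[Proposition 4.10]{lr} defines an extension $\cQ(\cN,\cM)$ of $\cN \ot \cM^\op$. Its index is $\sum_a d_a^2$, so it is complete. It also satisfies
\begin{equation}\label{eq-coset}
\cQ(I) \cap \cM^\op(I)' = \cN(I), \qquad \cQ(I) \cap \cN(I)' = \cM^\op(I).
\end{equation}
To see this, expand an element of $\cQ(I)$ in charged intertwiners. If it commutes with $\cN(I)$, then the slices of its coefficient of charge $a \ot \bar a$ intertwine $a$ with the identity of $\cN(I)$. They vanish unless $a$ is trivial. The other equation is symmetric.

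Representations of nets on $\RR$ are always locally normal. In a given representation of $\cQ$, let $L_a$ and $R_b$ be the von Neumann algebras generated by the intervals in $(-\infty,a]$ and in $[b,\infty)$. The next lemma uses the index computation of~\cite[Proposition 24]{klm}.

\begin{lemma}\label{lem-dual}
If $\cQ$ is complete, then $L_a' \cap R_b' = \cQ([a,b])$ for $a<b$ in every irreducible representation of $\cQ$.
\end{lemma}

\begin{proof}
Let $I_1 = [a-1,a]$, $I_2 = [a,b]$, and $I_3 = [b,b+1]$, with union $I$. Write $\cA_j = \cA(I_j)$ and $\cQ_j=\cQ(I_j)$. As a module over the type III factor $\cA(I)$, the representation is isomorphic to the vacuum sector of a circle containing $I$. So the pairs $(\cA_1,\cA_3)$ and $(\cA_2,\cA(I)')$ generate spatial tensor products, and $\cA_2 \vee \cA(I)'$ has index $\mu(\cA)$ in $(\cA_1 \vee \cA_3)'$.

For $c \in \cQ(J)$ and $y \in \cQ(J)'$ we have $cy = v_J^*\,\gamma_J(c)\,y\,v_J$. Hence $(\cQ_1,\cQ_3)$ and $(\cQ_2,\cQ(I)')$ also generate spatial tensor products. Consider the chains of factors
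\begin{gather*}
\cA_2 \vee \cQ(I)' \subset \cA_2 \vee \cA(I)' \subset (\cA_1 \vee \cA_3)', \\
\cA_2 \vee \cQ(I)' \subset \cQ_2 \vee \cQ(I)' \subset (\cQ_1 \vee \cQ_3)' \subset (\cA_1 \vee \cA_3)'.
\end{gather*}
The first has total minimal index $\lambda\mu(\cA) = \lambda^3$. The outer steps of the second have indices $\lambda$ and $\lambda^2$. By multiplicativity, $(\cQ_1 \vee \cQ_3)' = \cQ_2 \ot \cQ(I)'$. Therefore
\[
L_a' \cap R_b' = \cQ_2 \ot \big(\cQ(I)' \cap L_{a-1}' \cap R_{b+1}'\big),
\]
and the second factor is $\CC$ by additivity and irreducibility.
\end{proof}

\subsection*{Separating representations}
We regard a net $\cQ$ on $\RR$ as a quasi-local algebra on $\ZZ$ by putting $\cQ(S) = \bigvee_{n \in S}\cQ([n,n+1])$.

\begin{definition}
A representation of a net on $\RR$ is \emph{separating} if there is an integer $\ell > 0$ such that, for every $a$, the joint action of the local algebras in $(-\infty,a]$ and in $[a+\ell,\infty)$ is contained in the tensor product of a representation of the former with a representation of the latter.
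\end{definition}

\nid For an irreducible net $\cN$, the net $\cN \ot \cN^\op$ has an irreducible separating representation, the \emph{folded vacuum}; compare~\cite{jst,jones}. Identify $\RR$ with the interior of a compact interval $K$, and use the left and right actions on the vacuum sector $L^2\cN(K)$. They are jointly irreducible, because the interior subintervals generate the factor $\cN(K)$. Local normality and separation both follow from the split property for disjoint arcs of the circle $K \cup \bar K$.

\begin{proposition}\label{prop-sep}
For a complete extension $\cA \subset \cQ$, the following are equivalent.
\begin{enumerate}
\item[1.] $\cA$ has an irreducible separating representation.
\item[2.] $\cQ$ has an irreducible separating representation.
\item[3.] $\cQ$ is invertible and $[\cQ] = 0$ in $\Br(\ZZ)$.
\end{enumerate}
In a representation as in 2, there is a type I factor between $L_a$ and $L_{a+\ell}$ for every $a$.
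\end{proposition}

\begin{proof}
The composite of an irreducible representation with a homomorphism that has a conjugate is a finite sum of irreducibles. Indeed, the conjugate equations give a state on its commutant that satisfies a Pimsner--Popa inequality~\cite[Lemmas 2.7 and 3.2]{lro}. Applied to the inclusion, this shows that 2 implies 1.

Let $\pi$ be as in 1. Then $\pi \circ \gamma_J$ is a finite sum of irreducible representations of $\cQ$. Its restriction $\pi\circ\theta_J$ to $\cA$ is separating, because up to unitary equivalence $J$ can be moved into the gap between the half-lines. Choose intervals $J_1$ and $J_2$ in the two half-lines. For $c_1$ and $c_2$ in the corresponding algebras of $\cQ$, the isometry $v_{J_1}v_{J_2}$ intertwines $c_1c_2$ with $\gamma_{J_1}(c_1)\gamma_{J_2}(c_2)$. So $\pi \circ \gamma_J$ is separating for $\cQ$, and so are its summands. Thus 1 implies 2.

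Assume 2, and let $b = a + \ell$. By additivity and irreducibility, $L_a$ and $R_b$ are factors. By separation, their spatial tensor product acts normally. Its commutant contains $\cQ([a,b])$ and so is properly infinite. This action is therefore unitarily equivalent to a tensor product of actions of $L_a$ and $R_b$. We obtain a type I factor $\cB$ with $L_a \subset \cB \subset R_b'$, and Lemma~\ref{lem-dual} gives
\begin{equation}\label{eq-cut}
\cQ([t,b]) = (L_t' \cap \cB) \ot (R_b' \cap \cB') \qquad\text{for } t \leq a.
\end{equation}
Since $L_a$, $\cQ([a,b])$, and $R_b$ generate all operators, $\cB = L_a \vee (L_a' \cap \cB) \subset L_b$. This is the final assertion.

Choose type I factors $\cB_n$ between $L_{n\ell}$ and $L_{(n+1)\ell}$. The type I factors $\cB_n' \cap \cB_{n+1}$ commute, and by Lemma~\ref{lem-dual} they lie in $\cQ([n\ell,(n+2)\ell])$. Conversely, $\cQ([(m+1)\ell,n\ell])$ lies in $\cB_m' \cap \cB_n$, which is the tensor product of the factors with indices $m,\dots,n-1$. So $\cQ$ is isomorphic with finite spread to a spin system, and 3 holds.

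Finally assume 3. Each $\cQ([n,n+1])$ contains a unital type $\mathrm I_\infty$ factor. These factors split off a copy of $\Mat$, so $\cQ \cong \cQ \ot \Mat \cong \Mat$. The representation of a pure product state is irreducible and separating.
\end{proof}

\subsection*{Invertible defects}
We use the following facts about defects. A functor on bicolored intervals that restricts to the given nets, and satisfies isotony, locality, additivity, and the vacuum sector axiom, is a defect; continuity and Haag duality are consequences~\cite[Chapter 1]{bdh3}. In particular, complementary genuinely bicolored arcs have mutually commutant algebras on its vacuum sector $H_\cD$.

Divide the circle into a white arc, a black arc, and two genuinely bicolored arcs. By inner covariance, the choice of division is immaterial. An irreducible defect $\cD:\cN\ra\cM$ is \emph{finite} if the algebras of the two bicolored arcs generate a spatial tensor product on $H_\cD$, and the algebra generated by the other two arcs has finite index in its commutant. In that case $H_\cD$ is a sector between $\cD \circledast_\cM \cD^\dag$ and $1_\cN$, where $\cD^\dag$ is the color reverse of $\cD$. Here $1_\cN$ acts through the white arc, and the action of the fusion extends the actions of the other three arcs. The same holds with the colors exchanged~\cite[Section 2]{bdh},~\cite{bdh5}.

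\begin{proposition}\label{prop-defect}
Let $\cN$ and $\cM$ be irreducible finite nets such that $\cA = \cN \ot \cM^\op$ has type III algebras. Suppose that $\cA$ has a complete extension $\cQ$ satisfying~\eqref{eq-coset} and the conditions of Proposition~\ref{prop-sep}. Then $\cN$ and $\cM$ are Morita equivalent.
\end{proposition}

\begin{proof}
(1) \emph{The defect.} Work in an irreducible separating representation of $\cQ$, and choose a type I factor $\cB$ with $L_0 \subset \cB \subset L_\ell$. For $t \leq 0$ put $F_t = L_t' \cap \cB$, and put $G = R_\ell' \cap \cB'$. By~\eqref{eq-cut}, $\cQ([t,\ell]) = F_t \ot G$. So $F_t$ is a factor, and (E2) gives $F_t = \cA([t,0]) \vee F_0$.

Color the negative reals white and the positive reals black. Reflection identifies $\cM(J)$ with $\cM^\op(-J)$. For $t < 0 < u$, define
\[
\cD([t,u]) = \cN([t,0]) \vee F_0 \vee \cM^\op([-u,0]).
\]
In particular $\cD([t,-t]) = F_t$. An embedding of such intervals that is the identity near $0$ extends to a diffeomorphism of $\RR$ with compact support away from $0$. Let it act by conjugation with implementing unitaries in $\cN$ and $\cM^\op$. This action fixes $F_0$ and is the given one on the two nets, so it is independent of the choices and functorial. Intervals of the opposite orientation are assigned the opposite algebras. Isotony, locality, and additivity are immediate.

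For the vacuum sector axiom it suffices to treat $[t,-t]$. By (E3), with $\theta$ localized in $[0,\ell]$, there is an isomorphism of $\cA([t,0])$-bimodules
\[
L^2F_t \ot L^2G = L^2\cQ([t,\ell]) \simeq L^2\cA([t,\ell]).
\]
Let $J$ be a white or black end of $[t,-t]$. On the right-hand side, the actions of $J$ and $\bar J$ extend to $J \cup \bar J$, by the vacuum sector axiom for $\cN$ or $\cM$. By additivity, the extension acts on the factor $L^2F_t$ alone. So $\cD$ is an irreducible defect.

(2) \emph{Finiteness and duality.} Take $t < a < b < 0$ with $b = a + \ell$, and realize $H_\cD$ as $L^2F_t$. Use the white arc $J_w = [a,b]$ and the black arc $J_b = -J_w$. The two bicolored arcs have algebras $F_b$ and $F_a'$. If $\cB_1$ is a type I factor between $L_a$ and $L_b$, then $\cB_1' \cap \cB$ is a type I factor between $F_b$ and $F_a$. So $F_b$ and $F_a'$ generate a spatial tensor product.

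Their joint commutant is the relative commutant $F_a \cap F_b'$, which we may compute in the representation of $\cQ$. Its elements commute with $L_a$ and with $F_b \vee G \vee R_\ell = R_b$. By Lemma~\ref{lem-dual},
\[
F_a \cap F_b' = \cQ([a,b]).
\]
This contains $\cN(J_w) \ot \cM(J_b)$ with finite index, so $\cD$ is finite. Moreover,~\eqref{eq-coset} now gives the following statement on $H_\cD$:
\begin{itemize}
\item[$(*)$] The three arcs other than $J_w$ generate $\cN(J_w)'$, and the three arcs other than $J_b$ generate $\cM(J_b)'$.
\end{itemize}

(3) \emph{Invertibility.} Let $I$ be the union of $J_b$ with an adjacent bicolored arc $I_0$. The fusion of $\cD$ and $\cD^\dag$ over $\cM$ can be computed on
\[
H_\cD \boxtimes_{\cM(J_b)} \overline{H_\cD} = L^2\big(\cM(J_b)'\big).
\]
There the fusion algebra contains the left and right actions of $\cD(I_0)$, and it commutes with the left and right actions of $\cD(I)'$. By $(*)$, the algebras $\cD(I_0)$ and $\cD(I)'$ generate the factor $\cM(J_b)'$, so these four actions are jointly irreducible. A central element of the fusion algebra commutes with all four. Hence the fusion algebra is a factor.

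It therefore acts faithfully on the sector $H_\cD$ between $\cD \circledast_\cM \cD^\dag$ and $1_\cN$. By $(*)$, its image is the commutant of $\cN(J_w)$. So this sector is an invertible bimodule. Since bimodule maps between sectors are sector maps, by additivity, it is an invertible sector. Exchanging the colors gives an invertible sector between $\cD^\dag \circledast_\cN \cD$ and $1_\cM$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm-nets}}
A direct sum of invertible defects is invertible, so it is enough to count irreducible nets.

We may also assume that their algebras are of type III. Let $\cE$ be the Moonshine net, which has $\mu$-index $1$ and type III algebras~\cite{kl}. The net $\cE \ot \cE^\op$ is a complete extension of itself and has the folded vacuum representation. By Proposition~\ref{prop-defect}, it is Morita equivalent to the trivial net. We may therefore replace any $\cN$ by $\cN \ot \cE \ot \cE^\op$.

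There are countably many braided fusion categories up to equivalence~\cite{eno}, and a braided equivalence between unitary ones can be taken to be unitary~\cite{reutter}. So we fix a net $\cM$ and count the nets $\cN$ with $\Rep(\cN) \simeq \Rep(\cM)$. For each pair of such nets choose a unitary braided equivalence, and hence an extension $\cQ(\cN,\cN')$.

The net $\cQ(\cN,\cN') \ot \cQ(\cN',\cN)$ is a complete extension of $(\cN \ot \cN^\op) \ot (\cN' \ot \cN'^{\,\op})$. A product of two folded vacua is an irreducible separating representation of the latter. By Proposition~\ref{prop-sep}, $\cQ(\cN,\cN')$ is invertible, with inverse $\cQ(\cN',\cN)$. In the same way $[\cQ(\cM,\cM)] = 0$. Define
\[
\delta(\cN) = [\cQ(\cN,\cM)] \in \Br(\ZZ).
\]

Suppose that $\delta(\cN) = \delta(\cN')$. The two nets
\[
\cQ(\cN,\cM) \ot \cQ(\cM,\cN') \qquad\text{and}\qquad \cQ(\cN,\cN') \ot \cQ(\cM,\cM)
\]
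are complete extensions of the same net $\cN \ot \cM^\op \ot \cM \ot \cN'^{\,\op}$, and the first has class zero. By Proposition~\ref{prop-sep}, so does the second. Hence $[\cQ(\cN,\cN')] = 0$, and Proposition~\ref{prop-defect} shows that $\cN$ and $\cN'$ are Morita equivalent. By Theorem~\ref{thm-br}, $\delta$ takes only countably many values. \qed

\subsection*{Examples}

\begin{example}[The $E_8$ net on a lattice]
The $E_8$ net is invertible and has nonzero Brauer class~\cite[Theorem C]{jst}. Realize it in any way as a member of a splitting of a spin chain, of any range $r$. By Theorem~\ref{thm-gap}, every pure product state has mutual information greater than $\varepsilon_1$ between the two members on some interval of length $3r$. No choice of complementary system, of site dimensions, or of range lowers this bound. The same constant serves for every nonzero class in $\Br(\ZZ)$.
\end{example}

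\begin{example}[The Moonshine net]
Let $\cN$ and $\cM$ be positive-energy nets of $\mu$-index $1$ with a common completely rational subnet $\cP$ of finite index. By~\cite[Proposition 24]{klm}, $\cN \ot \cM^\op$ is a complete extension of $\cP \ot \cP^\op$. The folded vacuum of $\cP$ shows that its Brauer class is zero; compare~\cite[Section 7]{jones}. Regarding $\cN \ot \cM^\op$ as a complete extension of itself, we conclude from Proposition~\ref{prop-defect} that $\cN$ and $\cM$ are Morita equivalent.

The Moonshine net is a finite-index extension of 48 copies of the Ising net~\cite{kl}. So is the bosonization of 24 Dirac fermions, which is the net of the lattice $D_{24}^+$. These two nets therefore define the same local field theory. This answers the ungraded form of a question raised in~\cite{bdh}; we have not treated graded nets.
\end{example}

\end{document}
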